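\documentclass[a4paper]{amsart}
\usepackage{a4wide}
\usepackage{amsthm, amsmath, amssymb}
\usepackage{hyperref}
\usepackage{thm-restate}
\declaretheorem[numberwithin=section]{theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{example}{Example}

\DeclareMathOperator\Hom{Hom}
\newcommand{\alg}[1]{\ensuremath{\mathbf{#1}}}
\newcommand\cC{\ensuremath{\mathcal C}}
\newcommand\Kpoly{\ensuremath{\mathcal K_{poly}}}

\begin{document}

\title{Unique Factorization of Finite Idempotent Algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
We prove that every finite idempotent algebra is a direct product of directly indecomposable algebras in exactly one way, up to isomorphism and the order of the factors. This answers an old question in the theory of direct products. The case of semigroups was settled by McKenzie in 1972.

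We obtain the same conclusion for every finite algebra that has a one-element subalgebra and admits only polynomially many homomorphisms into it. In particular, this covers all finite algebras with a one-element subalgebra and a Taylor term.

Both proofs count homomorphisms. The second also uses an idea from the study of constraint satisfaction over finite structures: the homomorphisms into an algebra are controlled by polynomial operations that separate its points.
\end{abstract}

\section{Introduction}

Every finite algebra is a direct product of directly indecomposable algebras. It has the \emph{unique factorization property} if the indecomposable factors are determined up to isomorphism and order. Finite groups have this property by the Krull--Remak--Schmidt theorem. Finite algebras in general do not, even when they have a one-element subalgebra.

The classical positive results assume a one-element subalgebra together with some further structure. The Birkhoff--Ore theorem asks for permuting congruences, and J\'onsson~\cite{Jonsson} showed that for finite algebras a modular congruence lattice is enough. J\'onsson and Tarski~\cite{JT} ask for a binary operation for which the element of the subalgebra is neutral. The refinement theory of Chang, J\'onsson, and Tarski~\cite{CJT} covers semilattices and algebras with distributive congruence lattices. McKenzie extended this theory to many structures with a reflexive relation~\cite{McK71}, and he proved that finite idempotent semigroups factor uniquely~\cite{McK72}.

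These results leave open whether idempotence alone suffices, that is, whether a finite algebra factors uniquely as soon as \emph{every} element forms a subalgebra. We refer to~\cite[Chapter~5]{MMT} for this question and its background. We are not aware of an earlier solution.

In this paper we answer the question affirmatively. We first explain why it is a question about homomorphisms, and then state the results.

\subsection{Motivation}

Suppose that $\alg A\times\alg B\cong\alg C\times\alg D$. The usual way to compare $\alg A$ with $\alg C$ is to embed $\alg A$ into the product, project to $\alg C$, and come back. This gives a family of maps on $A$, indexed by the choices made in $\alg B$ and $\alg D$. For groups all these maps have the same kernel, and Fitting's lemma applies. For sets without operations the maps are almost arbitrary, and unique factorization holds for a different reason, the arithmetic of integers. An idempotent algebra can combine both behaviours.

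Barto, DeMeo, and Mottet~\cite{BDM} met a similar contrast when they asked which finite algebras admit only polynomially many homomorphisms into them. They describe a homomorphism into $\alg A$ by its image in a quotient of $\alg A$ and by its values under polynomial operations that separate points. By tame congruence theory~\cite{HM}, these polynomials can be chosen to take values in small subsets that carry a group or a semilattice operation, unless the unary type is present. We use separating polynomials to control the family of maps above, and we count the lifts of homomorphisms into a quotient to recover the factors.

\subsection{Idempotent algebras}

Our main result has no assumption on the signature, the identities, or the congruence lattice.

\begin{restatable}{theorem}{mainthm}\label{thm:main}
Every finite idempotent algebra has the unique factorization property.
\end{restatable}

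It applies, for instance, to all finite quandles, all finite modes, and all finite idempotent groupoids.

\subsection{Algebras with few homomorphisms}

Following~\cite{BDM}, let $\Kpoly$ be the class of finite algebras $\alg A$ for which $|\Hom(\alg X,\alg A)|$ is bounded by a polynomial in $|X|$. This class is closed under subalgebras and finite products, and it contains every finite algebra with a Taylor term~\cite{BDM}. For its members, one idempotent element is enough.

\begin{restatable}{theorem}{polythm}\label{thm:poly}
Every algebra in $\Kpoly$ with a one-element subalgebra has the unique factorization property. In particular, so does every finite algebra with a Taylor term and a one-element subalgebra.
\end{restatable}

Examples~\ref{ex:unary} and~\ref{ex:affine} show that neither hypothesis of the first assertion can be omitted.

\subsection{The method}

We show that indecomposable algebras are \emph{prime}: if they divide a product, then they divide a factor. Section~\ref{sec:red} reduces this to abelian algebras. In Section~\ref{sec:abelian} we find a congruence of an abelian factor modulo which Fitting's argument works. An entropy inequality then transfers the conclusion from the quotient to the algebra, up to an extra factor that is a class of the congruence. That class turns out to be a product of sets, and it can be cancelled.

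Several ingredients have older sources. Recovering isomorphisms from homomorphism counts is due to Lov\'asz~\cite{Lovasz}. Comparing two decompositions modulo a center is a theme of~\cite{JT,CJT,McK72}, and we do not claim novelty for Lemma~\ref{lem:center}. The divisibility argument in Lemma~\ref{lem:sets} is modelled on the treatment of indistinguishable vertices in products of graphs~\cite{McK71}. Lemma~\ref{lem:rect} is a variant of P\l onka's description of diagonal algebras~\cite{Plonka}. Our use of entropy was suggested by the Darmois--Skitovich theorem on independent linear forms.

\section{Basic definitions}

Algebras are finite and nonempty, and their signature is arbitrary. An algebra is \emph{idempotent} if it has no nullary operations and all its operations satisfy $f(x,\dots,x)\approx x$. A \emph{polynomial} is an operation obtained from a term operation by fixing some arguments, which we call its \emph{parameters}.

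\subsection{Products and primes}

We write $\alg A\mid\alg X$, and say that $\alg A$ \emph{divides} $\alg X$, if $\alg X\cong\alg A\times\alg B$ for some $\alg B$. An algebra is \emph{indecomposable} if it has at least two elements and is not a product of two smaller algebras.

A \emph{decomposition operation} of $\alg X$ is a homomorphism $g\colon\alg X^2\to\alg X$ satisfying
\[
g(x,x)=x,\qquad g(g(x,y),z)=g(x,z)=g(x,g(y,z)).
\]
These are exactly the maps $g((c,d),(c',d'))=(c,d')$ arising from decompositions $\alg X\cong\alg C\times\alg D$; see~\cite[Chapter~4]{MMT}.

When $\alg X$ has two decompositions, we write $\alg X=\alg A\times\alg B=\alg C\times\alg D$. The coordinates of $x\in X$ are then denoted $x_A,x_B,x_C,x_D$. We write $(a,b)$ for the element with coordinates $a\in A$ and $b\in B$, and $[c,d]$ for the element with coordinates $c\in C$ and $d\in D$. If $\{0\}$ is a subalgebra of $\alg X$, then its coordinates form subalgebras of the factors and are also denoted by $0$.

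\begin{definition}[Admissible class]
A class $\cC$ of algebras of one signature is \emph{admissible} if
\begin{itemize}
\item it is closed under isomorphisms and finite products,
\item each of its members has a one-element subalgebra, and
\item it contains every subalgebra of a member that itself has a one-element subalgebra.
\end{itemize}
An algebra $\alg P\in\cC$ with at least two elements is \emph{prime} (in $\cC$) if, for all $\alg C,\alg D\in\cC$, the relation $\alg P\mid\alg C\times\alg D$ implies $\alg P\mid\alg C$ or $\alg P\mid\alg D$.
\end{definition}

A divisor of a member of $\cC$ has a one-element subalgebra and embeds into that member, so it lies in $\cC$. We need two admissible classes in each signature: the idempotent algebras, and the members of $\Kpoly$ that have a one-element subalgebra.

\subsection{The center}

The \emph{center} $\zeta_{\alg X}$ consists of the pairs $(x,y)$ such that
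\[
t(x,\bar u)=t(x,\bar v)\iff t(y,\bar u)=t(y,\bar v)
\]
for all terms $t$ and all tuples $\bar u,\bar v$. It is a congruence~\cite[\S II.13]{BS}. The algebra is \emph{abelian} if its center is the full relation. In an abelian algebra, the truth of $t(\bar x,\bar u)=t(\bar x,\bar v)$ does not depend on the tuple $\bar x$. In particular, whether a unary polynomial identifies two given elements does not depend on its parameters.

We have $\zeta_{\alg A\times\alg B}=\zeta_{\alg A}\times\zeta_{\alg B}$. For the inclusion from left to right, use tuples $\bar u,\bar v$ that agree in one coordinate. Subalgebras and products of abelian algebras are abelian. If $\{0\}$ is a subalgebra, then $0/\zeta_{\alg X}$ is an abelian subalgebra.

\subsection{Entropy}

We write $H$ for the Shannon entropy of random variables with finitely many values. We use three facts~\cite[Chapter~2]{CT}.
\begin{itemize}
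\item $H(U\mid V)\le H(U)$, with equality if and only if $U$ and $V$ are independent.
\item If $W$ is a function of $V$, then $H(U\mid V)\le H(U\mid W)$.
\item If $U$ and $U'$ determine each other once $V$ is given, then $H(U\mid V)=H(U'\mid V)$.
\end{itemize}
A \emph{random homomorphism} $\alg T\to\alg X$ is a uniformly chosen element of $\Hom(\alg T,\alg X)$. This set is nonempty whenever $\alg X$ has a one-element subalgebra. A random homomorphism into a product is the same as a pair of independent random homomorphisms into the factors.

\section{Reductions}\label{sec:red}

Throughout this section, $\cC$ is an admissible class. All isomorphisms in our proofs ultimately come from the following theorem.

\begin{theorem}[\cite{Lovasz}]\label{thm:lovasz}
Finite algebras $\alg U$ and $\alg V$ are isomorphic if $|\Hom(\alg T,\alg U)|=|\Hom(\alg T,\alg V)|$ for every finite algebra $\alg T$ of their signature.
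\end{theorem}

It follows that a factor with a one-element subalgebra can be cancelled from both sides of an isomorphism. Hence, if all indecomposable members of $\cC$ are prime, then all members of $\cC$ factor uniquely: a factor in one factorization divides, and so is isomorphic to, a factor in the other, and we cancel it and continue by induction.

The first lemma allows us to discard unwanted prime factors.

\begin{lemma}\label{lem:primes}
Let $\alg F$ be a product of primes, possibly empty. Let $\alg A,\alg C,\alg U,\alg V\in\cC$, where $\alg A$ is indecomposable.
\begin{enumerate}
\item If $\alg A\times\alg F\cong\alg U\times\alg V$, then $\alg A\mid\alg U$ and $\alg V\mid\alg F$, or the same holds with $\alg U$ and $\alg V$ exchanged.
\item If $\alg A\mid\alg C\times\alg F$, then $\alg A\mid\alg C$ or $\alg A\mid\alg F$.
\end{enumerate}
\end{lemma}
\begin{proof}
Suppose that $\alg E\times\alg F\cong\alg U\times\alg V$ with $\alg E\in\cC$. A prime factor of $\alg F$ divides $\alg U$ or $\alg V$ and can be cancelled. Repeating this, we obtain
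\[
\alg F\cong\alg F_1\times\alg F_2,\qquad \alg U\cong\alg U'\times\alg F_1,\qquad \alg V\cong\alg V'\times\alg F_2,\qquad \alg E\cong\alg U'\times\alg V'.
\]
For (1), take $\alg E=\alg A$; one of $\alg U'$ and $\alg V'$ must be trivial. For (2), take $\alg E=\alg C$ and $\alg U=\alg A$; one of $\alg U'$ and $\alg F_1$ must be trivial.
\end{proof}

The second lemma turns probabilistic independence into a product decomposition.

\begin{lemma}\label{lem:slices}
Let $\{0\}$ be a subalgebra of $\alg A$, and let $\pi_i\colon\alg A\to\alg Y_i$ be homomorphisms for $i=1,2$. Put
\[
A_1=\{a\mid\pi_2(a)=\pi_2(0)\},\qquad A_2=\{a\mid\pi_1(a)=\pi_1(0)\},\qquad F=A_1\cap A_2.
\]
Suppose that for every finite $\alg T$ and a random homomorphism $\chi\colon\alg T\to\alg A$, the variables $\pi_1\chi$ and $\pi_2\chi$ are independent. Then $\alg A\times\alg F\cong\alg A_1\times\alg A_2$.
\end{lemma}
\begin{proof}
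The events $\chi(T)\subseteq A_1$ and $\chi(T)\subseteq A_2$ are independent, and their intersection is the event $\chi(T)\subseteq F$. Therefore
\[
|\Hom(\alg T,\alg A)|\cdot|\Hom(\alg T,\alg F)|=|\Hom(\alg T,\alg A_1)|\cdot|\Hom(\alg T,\alg A_2)|,
\]
and Theorem~\ref{thm:lovasz} applies.
\end{proof}

Next we observe that any two decompositions have a common refinement modulo the center.

\begin{lemma}\label{lem:center}
Let $\alg X=\alg A\times\alg B=\alg C\times\alg D$. There is a decomposition $\alg X/\zeta_{\alg X}=\alg Y_1\times\alg Y_2\times\alg Y_3\times\alg Y_4$ in which
\[
\alg A/\zeta_{\alg A}=\alg Y_1\times\alg Y_2,\quad \alg B/\zeta_{\alg B}=\alg Y_3\times\alg Y_4,\quad \alg C/\zeta_{\alg C}=\alg Y_1\times\alg Y_3,\quad \alg D/\zeta_{\alg D}=\alg Y_2\times\alg Y_4
\]
as quotients of $\alg X$.
\end{lemma}
\begin{proof}
Let $g(x,y)=[x_C,y_D]$. We claim that
\[
(x_B,y_B)\in\zeta_{\alg B}\implies(g(x,w)_B,\,g(y,w)_B)\in\zeta_{\alg B}\qquad\text{for all }w\in X.
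\]
Consider an equation $t(z,\bar u)=t(z,\bar v)$ over $\alg B$ that is solved by $g(x,w)_B$. Extend $\bar u$ and $\bar v$ to tuples in $X$ with equal $A$-coordinates. The solution set $E\subseteq X$ of the extended equation is a product in both decompositions, and it has the form
\[
E=A\times E_B=E_C\times E_D.
\]
It contains $g(x,w)$, so $x_C\in E_C$ and $w_D\in E_D$.

Now replace $\bar v$ by $g(\bar v,\bar u)$, computed entrywise. The new equation has the solution set $E^*=E_C\times D$. This set is also a product $E^*_A\times E^*_B$. Since it contains the nonempty set $A\times E_B$, we have $E^*_A=A$. From $x\in E^*$ we get $x_B\in E^*_B$, and then $y_B\in E^*_B$ by the definition of the center. Thus $y\in E^*$, which means $y_C\in E_C$. Hence $g(y,w)\in E$, and $g(y,w)_B$ solves the original equation. By symmetry in $x$ and $y$, the claim follows.

The claim also holds for the second argument of $g$, and with $A$ in place of $B$. So the operation induced by $g$ on $\alg A/\zeta_{\alg A}\times\alg B/\zeta_{\alg B}$ acts coordinatewise, by a decomposition operation on each factor. Let $\alg Y_1\times\alg Y_2$ and $\alg Y_3\times\alg Y_4$ be the resulting decompositions. Then $g$ induces the map $(y,y')\mapsto(y_1,y_2',y_3,y_4')$, which identifies the quotients $\alg C/\zeta_{\alg C}$ and $\alg D/\zeta_{\alg D}$ as stated.
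\end{proof}

Together, the three lemmas reduce our task to abelian algebras.

\begin{theorem}\label{thm:reduction}
If every abelian indecomposable member of $\cC$ is prime, then every member of $\cC$ has the unique factorization property.
\end{theorem}
\begin{proof}
Let $\alg A\in\cC$ be indecomposable and not abelian, and let $\alg X=\alg A\times\alg B=\alg C\times\alg D$ with all factors in $\cC$. We show that $\alg A$ divides $\alg C$ or $\alg D$.

Choose a subalgebra $\{0\}$ of $\alg X$. Let $\alg F_A,\alg F_B,\alg F_C,\alg F_D$ be the classes of $0$ modulo the centers of the four factors. They are abelian members of $\cC$, so they are products of primes.

Let $\pi_i\colon\alg X\to\alg Y_i$ be the maps given by Lemma~\ref{lem:center}. Both $\pi_1$ and $\pi_2$ factor through $\alg A$. Moreover, $\pi_1$ factors through $\alg C$ and $\pi_2$ through $\alg D$, so $\pi_1\chi$ and $\pi_2\chi$ are independent for a random homomorphism $\chi\colon\alg T\to\alg X$. Since $\chi_A$ is a random homomorphism into $\alg A$, Lemma~\ref{lem:slices} gives
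\[
\alg A\times\alg F_A\cong\alg A_1\times\alg A_2.
\]
By Lemma~\ref{lem:primes}(1), $\alg A$ divides $\alg A_1$ or $\alg A_2$. Exchanging $\alg C$ and $\alg D$ if necessary, we assume that it divides $\alg A_1$, whose universe is $\{a\in A\mid\pi_2(a)=\pi_2(0)\}$.

Put $C_1=\{c\in C\mid\pi_3(c)=\pi_3(0)\}$. The same use of Lemma~\ref{lem:slices}, for $\alg C$ and the maps $\pi_1,\pi_3$, shows that $\alg C_1\mid\alg C\times\alg F_C$. The set of $x\in X$ with $\pi_i(x)=\pi_i(0)$ for $i=2,3,4$ equals both $A_1\times F_B$ and $C_1\times F_D$. Hence
\[
\alg A\mid\alg A_1\mid\alg C_1\times\alg F_D\mid\alg C\times\alg F_C\times\alg F_D.
\]
As $\alg A$ is not abelian, it does not divide $\alg F_C\times\alg F_D$. Lemma~\ref{lem:primes}(2) gives $\alg A\mid\alg C$.
\end{proof}

\section{Abelian factors}\label{sec:abelian}

Subsection~\ref{subsec:general} gives a criterion for primeness in an arbitrary admissible class. Subsections~\ref{subsec:sets} and~\ref{subsec:mixed} verify it for abelian idempotent algebras, and Subsection~\ref{subsec:tct} does so for abelian algebras in $\Kpoly$. The main theorems are deduced in Subsection~\ref{subsec:cons}.

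\subsection{A general criterion}\label{subsec:general}

\begin{definition}[Rigid congruence]
Let $\cC$ be admissible and $\alg A\in\cC$. A congruence $\varrho$ of $\alg A$ is \emph{rigid} if the following hold.
\begin{itemize}
\item[(R1)] For every homomorphism $\Theta\colon\alg P\times\alg Q\to\alg A$ with $\alg P,\alg Q\in\cC$, and all $z,z'\in Q$, the truth of $\Theta(p,z)\mathrel\varrho\Theta(p,z')$ does not depend on $p\in P$.
\item[(R2)] For every homomorphism $\Theta\colon\alg A\times\alg P\to\alg A$ with $\alg P\in\cC$, and every $p\in P$, the map $\Theta(\cdot,p)$ preserves $\varrho$.
\item[(R3)] For every subalgebra $\{0\}$, the algebra $\alg F$ with universe $0/\varrho$ is a product of primes, and every subalgebra of $\alg A$ that divides $\alg F$ lies in a single $\varrho$-class.
\end{itemize}
\end{definition}

Since the factors of a product can be exchanged, (R1) and (R2) apply to either argument of a homomorphism.

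\begin{theorem}\label{thm:rigid}
An indecomposable member of $\cC$ that has a rigid congruence is prime.
\end{theorem}
\begin{proof}
Let $\varrho$ be a rigid congruence of the indecomposable algebra $\alg A$, and put $\bar{\alg A}=\alg A/\varrho$. If $\varrho$ is the full relation, then $\alg A$ is a product of primes by (R3), and hence prime. So assume that it is not.

Let $\alg X=\alg A\times\alg B=\alg C\times\alg D$ with all factors in $\cC$. Choose a subalgebra $\{0\}$ of $\alg X$ and put $F=0/\varrho$. By (R3), $\alg A$ does not divide $\alg F$.

Put $\alg P=\alg B\times\alg D$, and define homomorphisms $R\colon\alg A\times\alg P\to\alg A$ and $h\colon\alg A^2\to\alg A$ by
\[
R(a,(b,d))=[(a,b)_C,\,d]_A,\qquad h(x,y)=[(x,0)_C,\,(y,0)_D]_A.
\]
Note that $h(x,x)=x$ and $h(x,0)=R(x,0)$. Exchanging $\alg C$ and $\alg D$ replaces $h(x,y)$ by $h(y,x)$.

\medskip\noindent\emph{Step 1: a decomposition of $\bar{\alg A}$.}
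Let $n=|A|!$, and let $k(x,y)$ be the result of applying the map $h(\cdot,y)$ to $x$ exactly $n$ times. Then $k\colon\alg A^2\to\alg A$ is a homomorphism with $k(x,x)=x$ and
\[
k(k(x,y),y)=k(x,y).
\]
By (R2), $h$ and $k$ induce operations $\bar h$ and $\bar k$ on $\bar A$. By (R1), the displayed identity implies $\bar k(\bar k(x,y),z)=\bar k(x,z)$. For $u=\bar k(y,z)$ we have $\bar k(u,u)=u=\bar k(u,z)$, so (R1) also gives $\bar k(x,u)=\bar k(x,z)$.

Thus $\bar k$ is a decomposition operation. We write $\bar{\alg A}=\alg Y_1\times\alg Y_2$ with $\bar k(x,y)=(x_1,y_2)$, and let $\pi_i\colon\alg A\to\alg Y_i$ be the projections. Then
\[
\pi_1(u)=\pi_1(u')\iff k(u,0)\mathrel\varrho k(u',0),\qquad \pi_2(u)=\pi_2(u')\iff k(0,u)\mathrel\varrho k(0,u').
\]

\medskip\noindent\emph{Step 2: the two coordinates are independent.}
Define a homomorphism $R_n\colon\alg A\times\alg P^n\to\alg A$ by
\[
R_n(x,(p_1,\dots,p_n))=R(\cdots R(R(x,p_1),p_2)\cdots,p_n).
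\]
Then $R_n(x,0)=k(x,0)$. We claim that for every $v\in P^n$:
\begin{enumerate}
\item[(a)] $\pi_2(R_n(x,v))$ does not depend on $x$;
\item[(b)] $\pi_1(R_n(x,v))=\pi_1(R_n(x',v))$ if and only if $\pi_1(x)=\pi_1(x')$.
\end{enumerate}
Both statements hold for $v=0$. They follow for all $v$ by applying (R1) to the homomorphisms $(x,v)\mapsto k(0,R_n(x,v))$ and $(x,v)\mapsto k(R_n(x,v),0)$, respectively.

Fix a finite algebra $\alg T$. Operations on maps from $T$ are computed pointwise. If $\alpha,\beta,\delta$ are independent random homomorphisms from $\alg T$ into $\alg A,\alg B,\alg D$, then $(\alpha,\beta)_C$ is a random homomorphism into $\alg C$ that is independent of $\delta$. Hence $R(\alpha,(\beta,\delta))$ is a random homomorphism into $\alg A$.

Now let $\chi\colon\alg T\to\alg A$ and $\nu\colon\alg T\to\alg P^n$ be independent random homomorphisms. Applying the previous observation $n$ times, we see that $\chi'=R_n(\chi,\nu)$ has the same distribution as $\chi$. By (a), $\pi_2\chi'$ is a function of $\nu$. By (b), $\pi_1\chi'$ and $\pi_1\chi$ determine each other once $\nu$ is given. Therefore
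\[
H(\pi_1\chi'\mid\pi_2\chi')\ \ge\ H(\pi_1\chi'\mid\nu)\ =\ H(\pi_1\chi\mid\nu)\ =\ H(\pi_1\chi)\ =\ H(\pi_1\chi').
\]
So $\pi_1\chi'$ and $\pi_2\chi'$ are independent, and the same is true of $\pi_1\chi$ and $\pi_2\chi$.

\medskip\noindent\emph{Step 3: we may assume that $R$ is injective modulo $\varrho$.}
By Lemma~\ref{lem:slices} we have $\alg A\times\alg F\cong\alg A_1\times\alg A_2$, where $\alg A_i$ is a subalgebra of $\alg A$ that $\pi_i$ maps onto $\alg Y_i$. By Lemma~\ref{lem:primes}(1), one of $\alg A_1,\alg A_2$ divides $\alg F$, and by (R3) it lies in one $\varrho$-class. Hence $\alg Y_1$ or $\alg Y_2$ is trivial.

If $\alg Y_2$ is trivial, then $\bar k(x,y)=x$, so $\bar h(\cdot,0)$ is injective.

If $\alg Y_1$ is trivial, then $\bar k(x,y)=y$, and we show that $\bar h(0,\cdot)$ is injective. Suppose that $\bar h(0,y)=\bar h(0,y')$. By (R1), $\bar h(y,y')=\bar h(y,y)=y$. Iterating gives $y=\bar k(y,y')=y'$.

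After exchanging $\alg C$ and $\alg D$ if necessary, we may therefore assume that $\bar h(\cdot,0)$ is injective. By (R1) and (R2), $R(\cdot,p)$ then induces an injective map on $\bar A$ for every $p\in P$.

\medskip\noindent\emph{Step 4: $\alg A$ divides $\alg C$.}
Define $\varphi\colon\alg C\to\bar{\alg A}$ by $\varphi(c)=[c,0]_A/\varrho$. Let $\alpha,\beta,\gamma,\delta$ be the coordinates in $\alg A,\alg B,\alg C,\alg D$ of a random homomorphism $\alg T\to\alg X$, and let $\bar\alpha$ be $\alpha$ taken modulo $\varrho$.

By (R1), for each $d\in D$ the map $c\mapsto[c,d]_A/\varrho$ has the same kernel as $\varphi$. So $\bar\alpha$ and $\varphi\gamma$ determine each other once $\delta$ is given. We also have $\varphi\gamma=R(\alpha,(\beta,0))/\varrho$. By Step~3, $\bar\alpha$ and $\varphi\gamma$ therefore determine each other once $\beta$ is given. Since $\gamma$ is independent of $\delta$, and $\alpha$ of $\beta$, we obtain
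\[
H(\bar\alpha)\ \ge\ H(\bar\alpha\mid\delta)\ =\ H(\varphi\gamma)\ \ge\ H(\varphi\gamma\mid\beta)\ =\ H(\bar\alpha).
\]
Equality holds throughout, so $\varphi\gamma$ is independent of $\beta$.

We now condition on the event that $\beta$ is the constant map $0$, which has positive probability. On this event, $\varphi\gamma$ is constantly $0/\varrho$ if and only if $\bar\alpha$ is, by Step~3 and because $R(0,0)=0$. Both variables are independent of $\beta$, so their unconditional probabilities of being constantly $0/\varrho$ agree. With $C_0=\varphi^{-1}(0/\varrho)$, this reads
\[
\frac{|\Hom(\alg T,\alg C_0)|}{|\Hom(\alg T,\alg C)|}=\frac{|\Hom(\alg T,\alg F)|}{|\Hom(\alg T,\alg A)|}.
\]
As $\alg T$ was arbitrary, Theorem~\ref{thm:lovasz} gives $\alg A\times\alg C_0\cong\alg C\times\alg F$. By Lemma~\ref{lem:primes}(2), $\alg A$ divides $\alg C$.
\end{proof}

\subsection{Projection algebras}\label{subsec:sets}

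A \emph{projection algebra} is an algebra whose basic operations are all projections. A projection algebra with $mn$ elements is a product of projection algebras with $m$ and $n$ elements. So every projection algebra is a product of ones of prime cardinality.

\begin{lemma}\label{lem:sets}
A projection algebra of prime cardinality is prime in the class of idempotent algebras of its signature.
\end{lemma}
\begin{proof}
Let $\alg S$ be a projection algebra of prime cardinality $p$. After permuting the arguments of each operation symbol, we may assume that every basic operation of $\alg S$ is the first projection. We write basic operations as $f(x,\bar y)$.

Let $\alg X$ be idempotent. Its \emph{components} are the classes of the least equivalence relation that relates $x$ to $f(x,\bar y)$ for all $f$, $x$, and $\bar y$. Write $x\equiv x'$ if replacing $x$ by $x'$ in any argument of a basic operation, other than the first, never changes the value. Two components $K,K'$ are \emph{copies} if there is a bijection $\tau\colon K\to K'$ such that
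\begin{equation}\label{eq:copy}
\tau(x)\equiv x\qquad\text{and}\qquad\tau(f(x,\bar y))=f(\tau(x),\bar y)
\end{equation}
for all $x\in K$, all $f$, and all $\bar y$ in $X$. Being copies is an equivalence relation on the components. Let $c(\alg X)$ be the greatest common divisor of the sizes of its classes. Clearly $c(\alg S)=p$.

We claim that $c(\alg C\times\alg D)=c(\alg C)\,c(\alg D)$. By idempotence,
\begin{equation}\label{eq:move}
f\big((x,d),(y_1,d),\dots,(y_m,d)\big)=(f(x,\bar y),d),
\end{equation}
and symmetrically in the other coordinate. Hence the components of $\alg C\times\alg D$ are the sets $K\times L$, where $K$ and $L$ are components of the factors. The relation $\equiv$ holds in the product if and only if it holds in both coordinates. If $K,K'$ are copies and $L,L'$ are copies, then $K\times L$ and $K'\times L'$ are therefore copies.

Conversely, let $\tau=(\tau_1,\tau_2)\colon K\times L\to K'\times L'$ satisfy~\eqref{eq:copy}. Put $e=\tau_2(x,d)$. Since $e\equiv d$, we have $f(e,d,\dots,d)=f(e,e,\dots,e)=e$. Applying $\tau$ to~\eqref{eq:move} thus gives
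\[
\tau(f(x,\bar y),d)=\big(f(\tau_1(x,d),\bar y),\ \tau_2(x,d)\big).
\]
So $\tau_2(x,d)$ does not depend on $x\in K$. Symmetrically, $\tau_1(x,d)$ does not depend on $d\in L$. Hence $\tau$ is a product of two bijections, each satisfying~\eqref{eq:copy}. The class sizes in $\alg C\times\alg D$ are thus the pairwise products of the class sizes in the factors, and the claim follows.

Next, suppose that $p\mid c(\alg X)$. Partition the components into groups $K_1,\dots,K_p$ of mutual copies. In each group choose bijections $\tau_i\colon K_1\to K_i$ satisfying~\eqref{eq:copy}. The union $X_0$ of the sets $K_1$ is a subuniverse. Identify $S$ with $\{1,\dots,p\}$. The map $(x,i)\mapsto\tau_i(x)$ is a bijection from $X_0\times S$ to $X$, and it is a homomorphism because
\[
\tau_i(f(x,y_1,\dots,y_m))=f(\tau_i(x),y_1,\dots,y_m)=f(\tau_i(x),\tau_{j_1}(y_1),\dots,\tau_{j_m}(y_m)).
\]
So $\alg S\mid\alg X$.

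Finally, if $\alg S\mid\alg C\times\alg D$, then $p$ divides $c(\alg C)\,c(\alg D)$. It therefore divides one of the two numbers, and $\alg S$ divides the corresponding algebra.
\end{proof}

\subsection{Separating polynomials}\label{subsec:mixed}

In an idempotent algebra the unary type may be present, so the separating polynomials of~\cite{BDM} are not always available. We use the following polynomials in their place.

\begin{definition}[Mixed polynomial]
Let $t$ be a term. A \emph{translation of $t$ at position $i$} is a unary polynomial obtained by fixing all arguments of $t$ except the $i$th. A \emph{mixed polynomial} is a composition
\[
t_i\circ f\circ t_j\circ f',
\]
where $t_i,t_j$ are translations of the same term $t$ at different positions $i\ne j$, and $f,f'$ are arbitrary unary polynomials.
\end{definition}

We first describe the algebras in which mixed polynomials separate nothing.

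\begin{lemma}\label{lem:rect}
An idempotent algebra in which all mixed polynomials are constant is a product of projection algebras.
\end{lemma}
\begin{proof}
The hypothesis passes to quotients, so it suffices to treat an indecomposable algebra $\alg F$. Let $t$ be an $n$-ary term. In the left-hand side of
\begin{equation}\label{eq:diag}
t\big(t(x_{11},\dots,x_{1n}),\dots,t(x_{n1},\dots,x_{nn})\big)=t(x_{11},\dots,x_{nn}),
\end{equation}
each $x_{ij}$ with $i\ne j$ can be changed freely. Changing it to $x_{ii}$ proves the identity.

Let $d$ be a binary term. By~\eqref{eq:diag} it satisfies the identities of a decomposition operation, so it decomposes the \emph{set} $F$ as a product. Two elements $x,y$ have the same first coordinate if and only if $d(x,y)=y$. In that case, for every unary polynomial $f$ and every $u$,
\[
d(f(y),u)=d(f(d(x,y)),u)=d(f(d(x,x)),u)=d(f(x),u),
\]
because $d(f(d(x,\cdot)),u)$ is mixed. So the kernel of the first coordinate is a congruence, and by symmetry so is the other kernel. As $\alg F$ is indecomposable, $d$ is a projection.

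Now let $t$ be a basic operation, and put $d_i(x,y)=t(y,\dots,y,x,y,\dots,y)$ with $x$ at position $i$. If every $d_i$ were the second projection, then~\eqref{eq:diag} would give $x=t(d_1(x,y),\dots,d_n(x,y))=y$ for all $x,y$. Hence some $d_i$ is the first projection, and~\eqref{eq:diag} yields
\[
t(x_1,\dots,x_n)=d_i(t(x_1,\dots,x_n),y)=d_i(x_i,y)=x_i.\qedhere
\]
\end{proof}

The next lemma is the counterpart of the separation step in~\cite{BDM}. Under a mixed polynomial, the two arguments of a homomorphism no longer interact.

\begin{lemma}\label{lem:mixed}
Let $\alg A$ be abelian and idempotent, and let $\varrho$ consist of the pairs that no mixed polynomial separates. Then $\varrho$ is a rigid congruence in the class of idempotent algebras, and its classes are products of projection algebras.
\end{lemma}
\begin{proof}
A mixed polynomial precomposed with a unary polynomial is again mixed, so $\varrho$ is a congruence. Since $\alg A$ is abelian, whether a mixed polynomial separates two elements does not depend on its parameters.

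\emph{Condition} (R2). The map $\Theta(\cdot,p)$ is an endomorphism. If $x\mathrel\varrho y$, then the images of $x$ and $y$ are identified by all mixed polynomials with parameters in the range of this endomorphism, and hence by all mixed polynomials.

\emph{Condition} (R3). A $\varrho$-class is a subalgebra whose mixed polynomials are constant. By Lemma~\ref{lem:rect} it is a product of projection algebras, and by Lemma~\ref{lem:sets} it is a product of primes. If a subalgebra of $\alg A$ divides such a class, then its own mixed polynomials are constant. Since the parameters do not matter, it lies in one $\varrho$-class.

\emph{Condition} (R1). Let $\Theta\colon\alg P\times\alg Q\to\alg A$ be a homomorphism, where $\alg P$ and $\alg Q$ are idempotent. Fix $p_0\in P$ and $z_0\in Q$, and put $o=\Theta(p_0,z_0)$. Consider the expression of a mixed polynomial $M=t_i\circ f\circ t_j\circ f'$, where $f(x)=s(x,\bar c)$ for a term $s$. We interpret it in $\alg P$, $\alg Q$, and $\alg A$ by setting all parameters equal to $p_0$, $z_0$, and $o$, respectively. Then
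\[
M(\Theta(p,z))=\Theta(M(p),M(z)).
\]

Put $\hat p=f'(p)$, $\hat z=f'(z)$, and $w=M(z)$. By idempotence, $w=t(w,\dots,w)=s(w,\dots,w)$. Therefore
\begin{align*}
\Theta(M(p),w)&=t\big(\Theta(p_0,w),\dots,\Theta(ft_j(\hat p),w),\dots,\Theta(p_0,w)\big),\\
\Theta(ft_j(\hat p),w)&=s\big(\Theta(t_j(\hat p),w),\Theta(p_0,w),\dots,\Theta(p_0,w)\big),
\end{align*}
where the exceptional argument of $t$ is at position $i$.

To expand $\Theta(t_j(\hat p),w)$ we use a different expression for $w$. By definition, $w$ is the value of $t$ at a tuple with $ft_j(\hat z)$ at position $i$ and $z_0$ elsewhere. Likewise, $t_j(\hat p)$ is the value of $t$ at a tuple with $\hat p$ at position $j$ and $p_0$ elsewhere. Since $i\ne j$, the element $\Theta(t_j(\hat p),w)$ is the value of $t$ at a tuple with
\[
\Theta(\hat p,z_0)\text{ at position }j,\qquad\Theta(p_0,ft_j(\hat z))\text{ at position }i,\qquad o\text{ elsewhere}.
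\]

Combining the three expansions, we obtain a term $r$ such that
\[
M(\Theta(p,z))=r\big(\Theta(\hat p,z_0),\ \Theta(p_0,M(z)),\ \Theta(p_0,ft_j(\hat z)),\ o\big)
\]
for all $p$ and $z$. The first argument of $r$ depends only on $p$, and the others do not depend on $p$. Since $\alg A$ is abelian, the truth of $M(\Theta(p,z))=M(\Theta(p,z'))$ does not depend on $p$. This holds for every $M$, which proves (R1).
\end{proof}

\subsection{Tame congruence theory}\label{subsec:tct}

For algebras in $\Kpoly$ we can separate points into minimal sets, as in~\cite{BDM}. We need two known results. The notion of a strongly abelian congruence enters only through them.

\begin{theorem}[{\cite[Theorem 1]{BM}}]\label{thm:bm}
A finite algebra is in $\Kpoly$ if and only if none of its subalgebras has a nontrivial strongly abelian congruence.
\end{theorem}

\begin{theorem}[{\cite[Theorems 2.8, 5.6, 5.7, and Lemma 4.20]{HM}}]\label{thm:tct}
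Let $\alpha$ be a minimal congruence of a finite abelian algebra, and suppose that $\alpha$ is not strongly abelian. Then there are a unary polynomial $e$ with $e\circ e=e$ whose range $U$ contains two distinct $\alpha$-related elements, an element $b\in U$, and a ternary polynomial $d$ with values in $U$, such that
\[
d(x,x,x)=d(b,b,x)=d(x,b,b)=x\qquad\text{for all }x\in U.
\]
\end{theorem}

\begin{lemma}\label{lem:poly}
Let $\alg A\in\Kpoly$ be abelian, and let $\Theta\colon\alg P\times\alg Q\to\alg A$ be a homomorphism, where $\alg P,\alg Q$ are finite. Then the truth of $\Theta(p,z)=\Theta(p,z')$ does not depend on $p$.
\end{lemma}
\begin{proof}
Replacing $\alg A$ by the range of $\Theta$, we assume that $\Theta$ is surjective. Suppose that $\Theta(p,z)=\Theta(p,z')$, while $x=\Theta(p',z)$ and $y=\Theta(p',z')$ are distinct.

Let $\alpha$ be a minimal congruence below the congruence generated by $(x,y)$. By Theorem~\ref{thm:bm} it is not strongly abelian, so Theorem~\ref{thm:tct} provides $e$, $U$, $b$, and $d$. Two distinct $\alpha$-related elements of $U$ are connected by a chain of polynomial images of $\{x,y\}$. Applying $e$ to this chain, we find a unary polynomial $f$ with values in $U$ such that $f(x)\ne f(y)$.

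For $u,v\in U$ we have $d(u,u,u)=d(b,b,u)$. Since $\alg A$ is abelian, it follows that $d(u,u,v)=d(b,b,v)=v$. Similarly $d(v,u,u)=v$. So $(U;d)$ is an abelian idempotent algebra with a Mal'tsev operation. A projection algebra with at least two elements has no such operation. Hence the congruence of $(U;d)$ given by Lemma~\ref{lem:mixed} is the equality relation.

As $\Theta$ is surjective, we can choose preimages of the parameters of $f$ and $d$. This yields polynomials of $\alg P$ and $\alg Q$, also denoted $f$ and $d$, that commute with $\Theta$. Let $\lambda(u)=d(u,u,u)$, and choose $N\ge1$ such that $\lambda^{2N}=\lambda^N$ on both $P$ and $Q$. Put
\[
P'=\lambda^N(P),\qquad Q'=\lambda^N(Q),\qquad d'=\lambda^{2N-1}\circ d.
\]
Then $(P';d')$ and $(Q';d')$ are idempotent algebras. On $A$, the map $\lambda$ takes values in $U$ and fixes $U$ pointwise. Hence $\Theta$ restricts to a homomorphism
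\[
(P';d')\times(Q';d')\to(U;d).
\]
By Lemma~\ref{lem:mixed}, this restriction satisfies (R1) with respect to the equality relation.

However, $g=\lambda^N\circ f$ maps $P$ into $P'$ and $Q$ into $Q'$, and $\Theta(g(u),g(v))=f(\Theta(u,v))$ for all $u\in P$ and $v\in Q$. So $g(z)$ and $g(z')$ are identified by $\Theta(g(p),\cdot)$ but not by $\Theta(g(p'),\cdot)$, a contradiction.
\end{proof}

\subsection{Consequences and examples}\label{subsec:cons}

\mainthm*
\begin{proof}
Let $\cC$ be the class of finite idempotent algebras of the given signature. By Lemma~\ref{lem:mixed} and Theorem~\ref{thm:rigid}, its abelian indecomposable members are prime. Now apply Theorem~\ref{thm:reduction}.
\end{proof}

\polythm*
\begin{proof}
Let $\cC$ consist of the members of $\Kpoly$ of the given signature that have a one-element subalgebra. The equality relation of an abelian member of $\cC$ satisfies (R1) by Lemma~\ref{lem:poly}, and it trivially satisfies (R2) and (R3). We conclude by Theorems~\ref{thm:rigid} and~\ref{thm:reduction}.
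\end{proof}

The first example shows why we work modulo $\varrho$ and still keep track of the lifts to $\alg A$.

\begin{example}
Let $\alg A=(\mathbb Z_4;\,2y-x)$. Every term operation is a linear form with exactly one odd coefficient. So every mixed polynomial has an even linear coefficient, and the coefficient $2$ occurs. Hence $\varrho$ is congruence modulo $2$.

Both the quotient $\alg A/\varrho$ and the $\varrho$-classes are two-element projection algebras. In particular, every binary operation on $A/\varrho$ is a homomorphism, including the Boolean conjunction. By Lemma~\ref{lem:mixed}, the conjunction is not induced by any homomorphism $\alg A^2\to\alg A$.
\end{example}

The remaining two examples are classical. They show the limits of the theorems.

\begin{example}\label{ex:unary}
Let $\alg W$ be a two-element set with a constant unary operation, let $\alg 1$ be the one-element algebra, and let $+$ denote disjoint union. As in~\cite{HN}, we have
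\[
(\alg 1+\alg W+\alg W^2)\times(\alg 1+\alg W^3)\cong(\alg 1+\alg W)\times(\alg 1+\alg W^2+\alg W^4).
\]
The first factor has seven elements, so it is indecomposable and does not divide $\alg 1+\alg W$. If it divided $\alg 1+\alg W^2+\alg W^4$, then the cofactor would have three elements and a constant operation. The components would then have sizes $3,6,12$ rather than $1,4,16$. So a one-element subalgebra alone does not guarantee unique factorization.
\end{example}

\begin{example}\label{ex:affine}
For $i\in\{0,1\}$, let $\alg A_i=(\mathbb Z_2;\,x+y+z,\,x+i)$. Both algebras have a Mal'tsev operation, so they belong to $\Kpoly$. The map $(x,y)\mapsto(x,x+y)$ is an isomorphism $\alg A_1\times\alg A_1\to\alg A_1\times\alg A_0$, although $\alg A_0\not\cong\alg A_1$. So Theorem~\ref{thm:poly} needs the one-element subalgebra.
\end{example}

\section{Open problems}

Our proofs obtain isomorphisms by counting, and they do not exhibit them. Can the indecomposable factors of a finite idempotent algebra be computed in polynomial time from its operation tables?

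By Theorem~\ref{thm:reduction}, a failure of unique factorization among algebras with a one-element subalgebra is always witnessed by an abelian indecomposable algebra that is not prime. Which abelian algebras are prime among all finite algebras with a one-element subalgebra? An answer might lead to a description of the locally finite varieties in which all such algebras factor uniquely.

Finally, finiteness is used both in Theorem~\ref{thm:lovasz} and in the entropy inequalities. Does every infinite idempotent algebra whose congruence lattice has finite height factor uniquely?

\end{document}
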